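\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{enumerate}
\usepackage{cite}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\dist}{\mathop{\mathrm{dist}}\nolimits}
\newcommand{\tr}{\mathop{\mathrm{tr}}\nolimits}
\newcommand{\rank}{\mathop{\mathrm{rank}}\nolimits}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\ii}{{\rm i}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\one}{\mathbf{1}}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}{Remark}

\title[Kato's inequality for non-self-adjoint perturbations]
{Kato's eigenvalue inequality for non-self-adjoint perturbations of self-adjoint and normal operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

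\begin{document}

\begin{abstract}
We prove that, for an arbitrary self-adjoint operator $H_0$ and a compact operator $V$, the distances of the eigenvalues of $H_0+V$ from the spectrum of $H_0$ are weakly majorized, up to an absolute constant, by the singular values of $V$. This settles the trace class case of Kato's inequality for non-self-adjoint perturbations. It applies to discrete Schr\"odinger operators with complex $\ell^1$-potentials over any real background. For normal $H_0$ and each $p\geq1$, we determine the spectra for which the Schatten $p$-norm inequality holds: the $p$-th power of the distance function has to be comparable to a subharmonic function. Some exponent $p$ is admissible if and only if the complement of the spectrum is a John domain.
\end{abstract}
\maketitle

%=============================================================%
\section{Introduction and main results}
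%=============================================================%

A basic question about non-self-adjoint Schr\"odinger operators is how far a complex potential can move eigenvalues from the unperturbed spectrum. For a single eigenvalue, the answer is a spectral enclosure, such as those of~\cite{AAD,Fr11} for differential operators. For the discrete Schr\"odinger operator on $\ZZ$, Ibrogimov and \v{S}tampach~\cite{IS} found enclosures for all $\ell^p$-potentials and showed that their bound for $p=1$ is optimal; see~\cite{Chen} for recent work in higher dimensions. These results rely on detailed knowledge of the free resolvent, and they do not tell us how many eigenvalues can lie at a given distance.

A bound free of both limitations would be Kato's inequality
\begin{equation}\label{eq:kato}
 \sum_{\la\in\sigma_{\rm p}(H_0+V)}\dist(\la,\sigma(H_0))^p\leq C\|V\|_p^p ,
\end{equation}
where $\|\cdot\|_p$ is the Schatten norm. It holds with $C=1$ for all $p\geq1$ if both $H_0$ and $V$ are self-adjoint~\cite{Kato}. The same is true for arbitrary $V$ if $H_0=0$, by Weyl's inequality~\cite{Weyl}, and more generally if $H_0$ is normal with convex spectrum~\cite{Ha11}. Estimates for zeros of perturbation determinants give related bounds, but with a larger exponent on the left-hand side, see~\cite{BGK,DHK,FG}. Hansmann~\cite{Ha13} proved~\eqref{eq:kato} for every bounded self-adjoint $H_0$ and every $p>1$. His proof uses Matsaev's theorem on Volterra operators, which fails for $p=1$.

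As far as we know, two problems have remained open. The first is whether \eqref{eq:kato} holds for self-adjoint $H_0$ and $p=1$, which is the case of $\ell^1$-potentials; see~\cite{CZ} for results on finite gap Jacobi matrices. The second is for which normal operators \eqref{eq:kato} is true. It is false for the bilateral shift, and true for $p>1$ if $H_0$ is unitary with a spectral gap~\cite{Ha13}. This paper solves both problems.

Throughout, $H_0$ is a normal operator in a Hilbert space, $V$ is a compact operator with singular values $s_1(V)\geq s_2(V)\geq\dots$, and $H_V:=H_0+V$. In sums over $\sigma_{\rm p}(H_V)$, each eigenvalue is repeated according to its algebraic multiplicity, that is, the dimension of its root subspace. The example to keep in mind is the discrete Schr\"odinger operator in $\ell^2(\ZZ)$ given by
\begin{equation}\label{eq:model}
 H_0e_n:=e_{n-1}+w_ne_n+e_{n+1},\qquad Ve_n:=\upsilon_ne_n,\qquad n\in\ZZ .
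\end{equation}
Here $\upsilon$ is a complex sequence vanishing at infinity, and $w$ is any real sequence. The background $w$ may be periodic, quasi-periodic, random or unbounded, and $\sigma(H_0)$ may well be a Cantor set.

\begin{Theorem}\label{thm:sa}
Let $H_0$ be self-adjoint, not necessarily bounded, and let $V$ be compact. Let $\la_1,\dots,\la_m$ be eigenvalues of $H_V$, none of them repeated more often than its algebraic multiplicity. Then
\begin{equation}\label{eq:main}
 \sum_{j=1}^m\dist(\la_j,\sigma(H_0))\leq128\sum_{j=1}^ms_j(V).
\end{equation}
In particular, \eqref{eq:kato} holds for $p=1$ with $C=128$.
\end{Theorem}

Since \eqref{eq:main} is a weak majorization, it implies the corresponding inequality in every symmetric norm, with the same constant. For the operator~\eqref{eq:model}, and equally for its analogue on $\ZZ^d$, we obtain
\[
 \bigg(\sum_{\la\in\sigma_{\rm p}(H_V)}\dist(\la,\sigma(H_0))^p\bigg)^{1/p}\leq128\,\|\upsilon\|_{\ell^p},\qquad1\leq p<\infty .
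\]
Thus, for each $m$, all but at most $m-1$ eigenvalues lie in the enclosure
\[
 \big\{\la\in\CC\;\big|\;\dist(\la,\sigma(H_0))\leq128\,m^{-1/p}\|\upsilon\|_{\ell^p}\big\}.
\]
The range $p\geq1$ is optimal. We have not determined the best constant in~\eqref{eq:main}; it is at least $2$, see Section~\ref{sec:opt}.

The second result decides the validity of Kato's inequality for normal operators in terms of the geometry of the spectrum alone.

\begin{Theorem}\label{thm:normal}
Let $E\subset\CC$ be non-empty and compact, and let $1\leq p<\infty$. The following statements are equivalent.
\begin{enumerate}[\rm(a)]
\item There is a constant $C$ such that
\begin{equation}\label{eq:katoE}
 \sum_{\la\in\sigma_{\rm p}(H_V)}\dist(\la,E)^p\leq C\|V\|_p^p
\end{equation}
for every normal $H_0$ with $\sigma(H_0)\subset E$ and every compact $V$.
\item There are a constant $C$ and one normal operator $H_0$ with $\sigma(H_0)=\sigma_{\rm ess}(H_0)=E$ such that \eqref{eq:katoE} holds for every $V$ of finite rank.
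\item There are a constant $M\geq1$ and a subharmonic function $F$ on $\CC$ such that
\begin{equation}\label{eq:comp}
 F(z)\leq\dist(z,E)^p\leq MF(z),\qquad\forall z\in\CC .
\end{equation}
\end{enumerate}
The constant in {\rm(a)} can be chosen to depend only on $p$ and $M$. For $p>1$, the best constants in {\rm(a)} and {\rm(c)} satisfy $M\leq C\leq c_pM$.
\end{Theorem}

We call $p$ \emph{admissible} for $E$ if these conditions hold. If $p$ is admissible, then so is every $q>p$, because $F^{q/p}$ is subharmonic. We say that $\CC\setminus E$ is a \emph{John domain} (with centre at infinity) if there is $\kappa\geq1$ such that every $z\notin E$ is the initial point of a curve $\Gamma\colon[0,\infty)\to\CC$, parametrized by arc length, with
\begin{equation}\label{eq:john}
 \dist(\Gamma(l),E)\geq l/\kappa,\qquad\forall l\geq0 .
\end{equation}

\begin{Theorem}\label{thm:john}
A non-empty compact set $E\subset\CC$ has an admissible exponent if and only if $\CC\setminus E$ is a John domain.
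\end{Theorem}

\begin{Remark}
Theorem~\ref{thm:sa} can also be applied to resolvents. Let $H_0$ be self-adjoint, let $H$ be closed, and suppose that $(H-a)^{-1}-(H_0-a)^{-1}$ is of trace class for some $a\in\RR$. Then the sum of $\dist(\la,\sigma(H_0))$ over the eigenvalues of $H$ in any bounded set is finite.
\end{Remark}

The enclosures of~\cite{IS} come from a bound on the norm of the Birman--Schwinger operator. We use instead the counting function of its singular values, integrated against the Riesz measure of a subharmonic function $F$ as in~\eqref{eq:comp}. The key observation for Theorem~\ref{thm:sa} is that the distance from a subset of the real line is within a factor $2$ of a subharmonic function, however its gaps are arranged. The rest of that proof is linear algebra. For Theorem~\ref{thm:normal}, we adapt Cwikel's argument~\cite{Cw} if $p>1$. If $p=1$, we use Cuculescu's projections~\cite{Cuc} in the manner of noncommutative Calder\'on--Zygmund theory~\cite{Par,CCP}, together with the $T(1)$ theorem for the Cauchy integral. The necessity of~\eqref{eq:comp} follows by testing with Toeplitz matrices and applying Poletsky's theorem on analytic discs.

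Section~\ref{sec:BS} sets up a Birman--Schwinger principle for eigenvalue sums. The three theorems are proved in Section~\ref{sec:proofs}. Section~\ref{sec:opt} shows in which respects Theorem~\ref{thm:sa} cannot be improved, and Section~\ref{sec:ex} illustrates Theorems~\ref{thm:normal} and~\ref{thm:john} by examples.

%=============================================================%
\section{The Birman--Schwinger principle for eigenvalue sums}\label{sec:BS}
%=============================================================%

We write $\delta(z):=\dist(z,E)$, and $B(z,r)$ denotes the open disc. For a matrix $T$, let $n(s,T)$ be the number of its singular values larger than $s$. If $T$ is Hermitian, $n_\pm(s,T)$ is the number of eigenvalues of $\pm T$ larger than $s$. We use freely the relations $n(0,T)=\rank T$ and $n(s,T)\leq s^{-q}\|T\|_q^q$, as well as the Ky Fan inequalities~\cite[Chap.~II]{GK}
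\[
 n(s+t,S+T)\leq n(s,S)+n(t,T),\qquad n(st,ST)\leq n(s,S)+n(t,T).
\]

The first lemma reduces the problem to matrices. It also explains why the trace class inequality yields a majorization.

\begin{Lemma}\label{lem:red}
Let $E\subset\CC$ be closed. Suppose that \eqref{eq:katoE} holds whenever $H_0$ is a normal matrix with spectrum in $E$ and $V$ is a matrix. Then, for any normal operator $H_0$ with $\sigma(H_0)\subset E$, any compact $V$, and eigenvalues $\la_1,\dots,\la_m$ as in Theorem~\ref{thm:sa},
\[
 \sum_{j=1}^m\delta(\la_j)^p\leq C\sum_{j=1}^ms_j(V)^p .
\]
\end{Lemma}

\begin{proof}
There is an $m$-dimensional subspace $\mathcal L$ of the domain of $H_0$, invariant under $H_V$, on which $H_V$ has the eigenvalues $\la_1,\dots,\la_m$. Let $P$ be the orthogonal projection onto $\mathcal L$. Fix a dense sequence in $\sigma(H_0)$, and let $\phi_k(t)$ be the first point nearest to $t$ among its first $k$ terms. By the spectral theorem and dominated convergence, $\|(H_0-\phi_k(H_0))P\|_p\to0$.

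As $\phi_k$ takes finitely many values, $\mathcal L$ is contained in a finite-dimensional subspace $\mathcal H_k$ which reduces $\phi_k(H_0)$. The restriction $A_k$ of $\phi_k(H_0)$ to $\mathcal H_k$ is a normal matrix with spectrum in $E$. The operator
\[
 V_k:=(H_V-\phi_k(H_0))P=VP+(H_0-\phi_k(H_0))P
\]
maps $\mathcal H_k$ into itself, and $A_k+V_k=H_V$ on $\mathcal L$. Hence $\sum_j\delta(\la_j)^p\leq C\|V_k\|_p^p$. Finally, $\|V_k\|_p^p\to\|VP\|_p^p\leq\sum_{j\leq m}s_j(V)^p$.
\end{proof}

From now on, $A$ is a normal matrix with eigenprojections $\Pi_t$, $t\in\sigma(A)$, and $V$ is any matrix of the same size. Put
\[
 G:=(|V|+|V^*|)^{1/2},\qquad\text{so that}\qquad\|G^2\|_p\leq2\|V\|_p .
\]
The polar decomposition gives $V=|V^*|^{1/2}U|V|^{1/2}$ with $U$ unitary. Since $|V|\leq G^2$ and $|V^*|\leq G^2$, we have $V=GZG$ with $\|Z\|\leq1$. Our Birman--Schwinger operator is
\[
 K(z):=G(A-z)^{-1}G=\sum_{t\in\sigma(A)}\frac{G\Pi_tG}{t-z},\qquad z\notin\sigma(A).
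\]

\begin{Lemma}\label{lem:BS}
Let $F\geq0$ be a subharmonic function on $\CC$ which vanishes on $\sigma(A)$ and is $O(|z|^p)$ at infinity. Let $\nu:=\Delta F$. If
\begin{equation}\label{eq:weak}
 \int n(s,K(z))\dd\nu(z)\leq\gamma s^{-p},\qquad\forall s>0,
\end{equation}
then, for every integer $N>p$,
\[
 \sum_{\la\in\sigma_{\rm p}(A+V)}F(\la)\leq\frac{\gamma}{2\sin(\pi p/N)} .
\]
\end{Lemma}

\begin{proof}
As $F$ is finite everywhere, $\nu$ has no atoms, and $K(z)$ is defined $\nu$-almost everywhere. We multiply the perturbation determinants over the $N$-th roots of unity, a device familiar from resonance counting:
\[
 D(z):=\prod_{\omega^N=1}\frac{\det(A+\omega V-z)}{\det(A-z)}=\det\big(1-(-ZK(z))^N\big).
\]
At infinity, $\log|D|=O(|z|^{-N})$ and $\nabla\log|D|=O(|z|^{-N-1})$.

Let $\chi_\rho(z):=\chi(z/\rho)$, where $\chi$ is smooth, $0\leq\chi\leq1$, $\chi=1$ on $B(0,1)$, and $\chi=0$ outside $B(0,2)$. In the sense of distributions,
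\begin{equation}\label{eq:cutoff}
 \Delta(\chi_\rho F)=\chi_\rho\nu+2\operatorname{div}(F\nabla\chi_\rho)-F\Delta\chi_\rho .
\end{equation}
Put $L_w(z):=\log|z-w|$. Convolution with the fundamental solution gives
\[
 2\pi F(w)=\int L_w\chi_\rho\dd\nu-\int F\,\big(2\nabla\chi_\rho\cdot\nabla L_w+L_w\Delta\chi_\rho\big)\dd x\dd y
\]
for almost every $w\in B(0,\rho)$. Both sides are subharmonic there, so the identity holds for every such $w$.

We add these identities over the eigenvalues of all the matrices $A+\omega V$, and subtract $N$ times their sum over the eigenvalues of $A$. Since $F=0$ on $\sigma(A)$, the result is
\[
 2\pi\sum_{\omega^N=1}\ \sum_{\la\in\sigma_{\rm p}(A+\omega V)}F(\la)=\int\chi_\rho\log|D|\dd\nu+O(\rho^{p-N}),\qquad\rho\to\infty .
\]
Since $F\geq0$, the terms with $\omega\neq1$ may be dropped. By Weyl's inequality between eigenvalues and singular values~\cite{Weyl} and $\|Z\|\leq1$,
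\[
 \log|D(z)|\leq\sum_j\log\big(1+s_j(K(z))^N\big)=\int_0^\infty\frac{Ns^{N-1}}{1+s^N}\,n(s,K(z))\dd s .
\]
It remains to use~\eqref{eq:weak} and $\int_0^\infty Ns^{N-1-p}(1+s^N)^{-1}\dd s=\pi/\sin(\pi p/N)$.
\end{proof}

%=============================================================%
\section{Proofs}\label{sec:proofs}
%=============================================================%

\subsection{Proof of Theorem~\ref{thm:sa}}
By Lemma~\ref{lem:red}, it suffices to prove that
\begin{equation}\label{eq:matrix}
 \sum_{\la\in\sigma_{\rm p}(A+V)}\dist(\la,\sigma(A))\leq128\,\|V\|_1
\end{equation}
for a Hermitian matrix $A$. Put $E:=\sigma(A)\cup\{t\in\RR\mid|t|\geq L\}$, where $L>\|A\|$ is so large that $\delta(\la)=\dist(\la,\sigma(A))$ for all eigenvalues $\la$ of $A+V$. The set $\RR\setminus E$ consists of finitely many bounded gaps.

\smallskip\noindent
\textbf{Step 1: a subharmonic substitute for the distance.}
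With each gap $(c-r,c+r)$ we associate the open square $|x-c|+|y|<r$. Define
\[
 F(x+\ii y):=\begin{cases}
 \dfrac{r^2-(x-c)^2+y^2}{2r}&\text{in the square of the gap }(c-r,c+r),\\[2mm]
 |y|&\text{outside all squares.}
 \end{cases}
\]
The function $F$ is harmonic in each square. There we have
\[
 F(x+\ii y)-|y|=\frac{(r-|y|)^2-(x-c)^2}{2r}.
\]
This difference is positive inside the square. It vanishes on the sides, where its inner normal derivative is $\sqrt2\,|x-c|/r$. Hence $F$ is non-negative and Lipschitz, and it vanishes on $E$.

The Laplacian $\nu$ of $F$ is given by the jumps of the normal derivative. It equals $2r^{-1}|x-c|\dd x$ on each side of a square, and $2\dd x$ on the two rays. In particular, $F$ is subharmonic, and for Borel functions $\varphi\geq0$,
\begin{equation}\label{eq:nu}
 \int\varphi\dd\nu\leq2\int_\RR\big(\varphi(x+\ii\delta(x))+\varphi(x-\ii\delta(x))\big)\dd x .
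\end{equation}

We claim that
\begin{equation}\label{eq:2F}
 \delta(z)\leq2F(z),\qquad\forall z\in\CC .
\end{equation}
Let $z=x+\ii y$ and $d:=\delta(x)$, so that $\delta(z)=\sqrt{d^2+y^2}$. Outside the squares, $d\leq|y|$ and the claim is clear. In a square, we may assume $r=1$ by scaling. Then $|y|<d\leq1$, $2F(z)=2d-d^2+y^2$, and $\delta(z)\leq d+y^2/(2d)$. If $d\geq1/2$, then $y^2/(2d)\leq y^2$. If $d<1/2$, then $y^2/(2d)\leq d/2\leq d-d^2$. This proves~\eqref{eq:2F}.

\smallskip\noindent
\textbf{Step 2: the real axis.}
We recall the matrix form of Boole's identity,
\begin{equation}\label{eq:boole}
 \int_\RR n_\pm(s,K(x))\dd x=\frac{\tr G^2}{s},\qquad\forall s>0 .
\end{equation}
Let $\mathcal N(x,T)$ be the number of eigenvalues of $T$ below $x$. For $x\notin\sigma(A)$, count the negative eigenvalues of the block matrix $\left(\begin{smallmatrix}A-x&G\\G&s\end{smallmatrix}\right)$ by means of each of its two Schur complements. This gives
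\[
 n_+(s,K(x))=\mathcal N(x,A-G^2/s)-\mathcal N(x,A).
\]
The integral of the right-hand side is $\tr A-\tr(A-G^2/s)$. The formula for $n_-$ follows on replacing $A$ and $x$ by $-A$ and $-x$.

\smallskip\noindent
\textbf{Step 3: from the squares to the real axis.}
For $x\in\RR\setminus\sigma(A)$, put $d:=\delta(x)$, $z:=x+\ii d$, and $x_\pm:=x\pm d/2$. We show that
\begin{equation}\label{eq:compare}
 n(2s,K(z))\leq2n_+(s,K(x_+))+2n_-(s,K(x_-)).
\end{equation}
This is obvious for $d=0$, so let $d>0$. Set
\[
 X:=\tfrac12\big(K(x_+)+K(x_-)\big),\qquad Y:=\tfrac12\big(K(x_+)-K(x_-)\big).
\]
For $t\in\sigma(A)$, the number $u:=(t-x)/d$ satisfies $|u|\geq1$. The coefficients of $G\Pi_tG/d$ in $K(z)$, $X$ and $Y$ are, respectively,
\[
 \frac1{u-\ii},\qquad\frac{u}{u^2-1/4},\qquad\frac{1/2}{u^2-1/4}.
\]
Thus $Y\geq0$. Moreover,
\[
 \bigg|\frac1{u-\ii}-\frac u{u^2-1/4}\bigg|=\frac{|\ii u-1/4|}{|u-\ii|\,(u^2-1/4)}\leq\frac1{u^2-1/4},
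\]
and the Cauchy--Schwarz inequality yields, for all vectors $f,g$,
\begin{equation}\label{eq:KX}
 |\langle(K(z)-X)f,g\rangle|\leq2\langle Yf,f\rangle^{1/2}\langle Yg,g\rangle^{1/2}.
\end{equation}

Let $\mathcal M$ be the intersection of the spectral subspace of $K(x_+)$ for $(-\infty,s]$ with that of $K(x_-)$ for $[-s,\infty)$. Its codimension is at most $k:=n_+(s,K(x_+))+n_-(s,K(x_-))$. As quadratic forms on $\mathcal M$, we have $X+Y\leq s$ and $X-Y\geq-s$, that is, $\pm X\leq s-Y$. Therefore, for unit vectors $f,g\in\mathcal M$,
\[
 |\langle Xf,g\rangle|\leq\big(s-\langle Yf,f\rangle\big)^{1/2}\big(s-\langle Yg,g\rangle\big)^{1/2}.
\]
Adding~\eqref{eq:KX} and using the Cauchy--Schwarz inequality in $\RR^2$, we get $|\langle K(z)f,g\rangle|\leq2s$. So the compression of $K(z)$ to $\mathcal M$ has norm at most $2s$. It differs from $K(z)$ by a matrix of rank at most $2k$, which proves~\eqref{eq:compare}.

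\smallskip\noindent
\textbf{Step 4: conclusion.}
The maps $x\mapsto x_\pm$ are piecewise linear bijections of $\RR$ with slopes at least $1/2$. Also $K(\bar z)=K(z)^*$. From \eqref{eq:nu}, \eqref{eq:compare} and \eqref{eq:boole} we obtain
\[
 \int n(2s,K(z))\dd\nu(z)\leq16\int_\RR\big(n_+(s,K(x))+n_-(s,K(x))\big)\dd x=\frac{32\tr G^2}s=\frac{128\|V\|_1}{2s}.
\]
Lemma~\ref{lem:BS} with $p=1$ and $N=2$ gives $\sum_\la F(\la)\leq64\|V\|_1$. Together with~\eqref{eq:2F}, this is~\eqref{eq:matrix}.
\qed

\subsection{Proof of Theorem~\ref{thm:normal}}
The implication (a)$\Rightarrow$(b) is immediate: take a diagonal operator in which each point of a countable dense subset of $E$ is repeated infinitely often. For (b)$\Rightarrow$(c), we need the one-variable case of a theorem of Poletsky~\cite{Pol}, see also~\cite{BuS}. It is usually stated for maps holomorphic near the closed unit disc, which can be replaced by their Taylor polynomials.

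\begin{Theorem}[Poletsky]\label{thm:pol}
Let $\varphi\colon\CC\to[0,\infty)$ be continuous. Then the largest subharmonic minorant of $\varphi$ is
\[
 z\mapsto\inf\bigg\{\frac1{2\pi}\int_0^{2\pi}\varphi(g(e^{\ii\theta}))\dd\theta\;\bigg|\;g\text{ is a polynomial and }g(0)=z\bigg\}.
\]
\end{Theorem}

\begin{proof}[Proof of {\rm(b)}$\Rightarrow${\rm(c)}]
Let $g(\zeta)=\sum_lg_l\zeta^l$ be a polynomial. Let $J$ be the nilpotent Jordan block of size $n$, and let $U$ be the cyclic shift which differs from $J$ in one entry. Both are contractions, so $\|J^l-U^l\|_p\leq l$.

The matrix $g(U)$ is normal, with eigenvalues $g(e^{2\pi\ii k/n})$. Replace each of them by a nearest point of $E$, keeping the eigenvectors, and call the resulting matrix $A$. Since $E=\sigma_{\rm ess}(H_0)$, we can choose orthonormal approximate eigenvectors of $H_0$ for the eigenvalues of $A$. They define an isometry $W$ on $\CC^n$ with $\|H_0W-WA\|_p\leq1$.

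Put $V:=(Wg(J)-H_0W)W^*$. Then $H_VW=Wg(J)$, so $g(0)$ is an eigenvalue of $H_V$ of algebraic multiplicity at least $n$. Moreover,
\[
 \|V\|_p\leq1+\sum_ll|g_l|+\bigg(\sum_{k=1}^n\delta\big(g(e^{2\pi\ii k/n})\big)^p\bigg)^{1/p}.
\]
We insert this into~\eqref{eq:katoE}, divide by $n$, and let $n\to\infty$. The result is
\[
 \delta(g(0))^p\leq\frac C{2\pi}\int_0^{2\pi}\delta(g(e^{\ii\theta}))^p\dd\theta .
\]
By Theorem~\ref{thm:pol}, the largest subharmonic minorant of $\delta^p$ satisfies~\eqref{eq:comp} with $M=C$.
\end{proof}

We turn to (c)$\Rightarrow$(a). By Lemmas~\ref{lem:red} and~\ref{lem:BS}, the task is to establish~\eqref{eq:weak} for $\nu=\Delta F$. Let $\bar F(t,r)$ be the mean of $F$ over the circle $\partial B(t,r)$. For $t\in E$ we have $F(t)=0$, and Jensen's formula reads
\begin{equation}\label{eq:jensen}
 \int_0^r\frac{\nu(B(t,u))}u\dd u=2\pi\bar F(t,r).
\end{equation}

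\begin{proof}[Proof of {\rm(c)}$\Rightarrow${\rm(a)} for $p>1$]
Here $c_p$ denotes various constants depending only on $p$. Since $\bar F(t,2r)\leq(2r)^p$, formula~\eqref{eq:jensen} gives $\nu(B(t,r))\leq c_pr^p$. As $p>1$, it follows that
\begin{equation}\label{eq:pot}
 \int_{|z-t|\leq r}\frac{\dd\nu(z)}{|z-t|}\leq c_pr^{p-1},\qquad\forall t\in E,\ r>0 .
\end{equation}

Fix $s>0$ and let $T:=G|A-z|^{-1/2}$. Then $K(z)$ is the product of $T$, a unitary matrix and $T^*$, so $n(25s,K(z))\leq2n(5\sqrt s,T)$. For $k,l\in\ZZ$, put
\[
 G_k:=G\,\one_{(2^{k-1},2^k]}(G^2/s),\qquad S_l:=|A-z|^{-1/2}\,\one_{(2^{l-1},2^l]}(|A-z|).
\]
Following~\cite{Cw}, we split $T=T_1+T_2$, where $T_1:=\sum_{l>k}G_kS_l$ and $T_2:=\sum_{l\leq k}G_kS_l$.

For fixed $j=l-k$, the matrices $G_kS_{k+j}$ have mutually orthogonal ranges, and so do their adjoints. Each has norm at most $2^{(1-j)/2}\sqrt s$. Summing over $j\geq1$, we get $\|T_1\|\leq4\sqrt s$, and hence $n(5\sqrt s,T)\leq\|T_2\|_2^2/s$. Next,
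\[
 \|T_2\|_2^2=\sum_k\ \sum_{t\in\sigma(A),\,|t-z|\leq2^k}\frac{\tr(G_k^2\Pi_t)}{|t-z|}.
\]
By~\eqref{eq:pot},
\[
 \int n(25s,K(z))\dd\nu(z)\leq\frac{c_p}s\sum_k2^{k(p-1)}\tr G_k^2\leq c_ps^{-p}\tr G^{2p}.
\]
Thus \eqref{eq:weak} holds with $\gamma=c_p\|V\|_p^p$, and \eqref{eq:katoE} follows with $C=c_pM$.
\end{proof}

For $p=1$, the integral in~\eqref{eq:pot} diverges and we must use the cancellation in the Cauchy kernel. We need a geometric lemma, which will also give one half of Theorem~\ref{thm:john}.

\begin{Lemma}\label{lem:john}
If \eqref{eq:comp} holds, then $\CC\setminus E$ is a John domain, with $\kappa$ depending only on $p$ and $M$.
\end{Lemma}

\begin{proof}
Put $\eps:=\frac12(2M)^{-1/p}$. Let $z\notin E$, and consider the circle of radius $(1-\eps)\delta(z)$ about $z$. On its arc of angle $2\eps$ facing a nearest point of $E$, we have $\delta\leq2\eps\delta(z)$, and so $F\leq\delta(z)^p/(2M)\leq F(z)/2$. By the sub-mean value inequality, the circle contains a point $z'$ with $F(z')\geq(1+\frac\eps{2\pi})F(z)$. On the segment $[z,z']$ we have $\delta\geq\eps\delta(z)$.

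Iteration produces a polygonal line with vertices $z=z_0,z_1,\dots$ With $\vartheta:=(1+\frac\eps{2\pi})^{-1/p}$, the inequalities~\eqref{eq:comp} give $\delta(z_j)\leq M^{1/p}\vartheta^{k-j}\delta(z_k)$ for $j\leq k$. So the line has infinite length, and its length up to $z_{k+1}$ is at most $M^{1/p}\delta(z_k)/(1-\vartheta)$. This proves~\eqref{eq:john} with $\kappa=M^{1/p}/(\eps(1-\vartheta))$.
\end{proof}

We also use the following special case of the $T(1)$ theorem for non-doubling measures~\cite{NTV,Tol}. Its weak boundedness hypothesis is automatic here, because the kernel is antisymmetric.

\begin{Theorem}[$T(1)$ theorem for the Cauchy integral]\label{thm:T1}
Let $\sigma$ be a compactly supported positive measure on $\CC$, and put
\[
 \mathcal C^\sigma_\eps f(z):=\int_{|\tau-z|>\eps}\frac{f(\tau)}{\tau-z}\dd\sigma(\tau).
\]
Suppose that $\sigma(B(z,\eps))\leq\eps$ and $|\mathcal C^\sigma_\eps1(z)|\leq1$ for all $z\in\CC$ and $\eps>0$. Then the norms of the operators $\mathcal C^\sigma_\eps$ on $L^2(\sigma)$ are bounded by an absolute constant.
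\end{Theorem}

\begin{proof}[Proof of {\rm(c)}$\Rightarrow${\rm(a)} for $p=1$]
The constants implicit in $\lesssim$ depend only on $M$. We may take for $F$ the largest subharmonic minorant of $\delta$. Since $F(\cdot+h)-|h|$ is again a subharmonic minorant for each $h\in\CC$, the function $F$ is $1$-Lipschitz.

\smallskip\noindent
\textbf{Step 1: the size of $\nu$.}
We claim that, for all $r>0$,
\begin{equation}\label{eq:reg}
 \nu(B(z,r))\leq2\pi r\quad(z\in\CC),\qquad\nu(B(t,r))\gtrsim r\quad(t\in\partial E).
\end{equation}
The first bound follows from $\int\varphi\dd\nu=-\int\nabla\varphi\cdot\nabla F\leq\|\nabla\varphi\|_{L^1}$ by letting $\varphi$ approximate the indicator function of the disc.

For the second, start a curve from Lemma~\ref{lem:john} at a point of $B(t,r/4)\setminus E$, and let $w:=\Gamma(r/4)$. Then $|w-t|<r/2$ and $F(w)\geq r/(4\kappa M)$. Since $F\geq0$, the Poisson integral gives $\bar F(t,r)\geq F(w)/3\geq2\eta r$, where $\eta:=1/(24\kappa M)$. On the other hand, \eqref{eq:jensen} and the first bound give
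\[
 2\pi\bar F(t,r)\leq2\pi\eta r+\nu(B(t,r))\log(1/\eta).
\]
The claim follows.

\smallskip\noindent
\textbf{Step 2: the Cauchy integral on $L^2(\nu)$.}
Let $\rho$ be so large that $E\subset B(0,\rho)$, and put $\sigma:=\chi_\rho\nu$. By~\eqref{eq:cutoff}, $\sigma$ is the sum of $\Delta(\chi_\rho F)$ and a function of size $O(1/\rho)$ which vanishes outside $B(0,2\rho)$. The Cauchy transform of the first term is $-4\pi\,\partial_z(\chi_\rho F)$. Hence $|\int(\tau-w)^{-1}\dd\sigma(\tau)|$ is bounded by an absolute constant for Lebesgue almost every $w$.

The mean of $(\tau-w)^{-1}$ over $w\in B(z,\eps)$ equals $(\tau-z)^{-1}$ if $|\tau-z|>\eps$, and has modulus at most $1/\eps$ otherwise. In view of~\eqref{eq:reg}, $|\mathcal C_\eps^\sigma1|$ is therefore bounded everywhere by an absolute constant. We apply Theorem~\ref{thm:T1} to a fixed multiple of $\sigma$ and let $\rho\to\infty$. Working entry by entry, we obtain
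\begin{equation}\label{eq:L2}
 \int\|\mathcal C^\nu_\eps g\|_2^2\dd\nu\lesssim\int\|g\|_2^2\dd\nu
\end{equation}
for all $\eps>0$ and all bounded, compactly supported matrix-valued functions $g$.

\smallskip\noindent
\textbf{Step 3: reduction to $\sigma(A)\subset\partial E$.}
Let $t\in\sigma(A)$. By the maximum principle and the Hahn--Banach theorem, there is a probability measure $\omega_t$ on $\partial E$ such that $h(t)=\int h\dd\omega_t$ for all $h$ holomorphic near $E$. Approximate these measures weakly by probability measures $\omega_{t,k}$ supported on finite sets $E_k\subset\partial E$.

Let $A_k$ be the multiplication by $\tau$ on the space of vector-valued functions of $\tau\in E_k$. Define an isometry into this space by $(W_kf)(\tau):=\sum_t\omega_{t,k}(\{\tau\})^{1/2}\Pi_tf$. Then $W_k^*(A_k-z)^{-1}W_k\to(A-z)^{-1}$ locally uniformly in $\CC\setminus E$. With $V_k:=W_kVW_k^*$, we have $\|V_k\|_1=\|V\|_1$ and
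\[
 \det\big(1+V_k(A_k-z)^{-1}\big)\to\det\big(1+V(A-z)^{-1}\big)
\]
locally uniformly in $\CC\setminus E$. The limit is a non-zero rational function. By Hurwitz's theorem, \eqref{eq:katoE} for the pairs $A_k,V_k$ implies \eqref{eq:katoE} for the pair $A,V$. So we assume from now on that $\sigma(A)\subset\partial E$.

\smallskip\noindent
\textbf{Step 4: cubes.}
Fix $s>0$. We use Christ's construction~\cite{Chr} on the finite set $\sigma(A)$. Choose $k_0\in\ZZ$ such that $8^{-k_0}$ exceeds both $\|G^2\|/s$ and the diameter of $\sigma(A)$. For $k\geq k_0$, choose maximal $8^{-k}$-separated subsets $\Lambda_k$ of $\sigma(A)$ with $\Lambda_k\subset\Lambda_{k+1}$. To each point of $\Lambda_{k+1}$ assign a nearest point of $\Lambda_k$ as its parent. Since $\Lambda_k=\sigma(A)$ for large $k$, every $t\in\sigma(A)$ has an ancestor in each $\Lambda_k$, at distance less than $\frac87\cdot8^{-k}$.

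The \emph{cube} $Q$ of generation $k$ with centre $c_Q\in\Lambda_k$ and size $\ell_Q:=8^{-k}$ is the set of all descendants of $c_Q$. Cubes of different generations are regarded as different, and $\hat Q$ denotes the parent cube of $Q$. We have
\[
 \sigma(A)\cap B(c_Q,\ell_Q/3)\subset Q\subset B(c_Q,2\ell_Q).
\]
Indeed, if $|t-c_Q|<\ell_Q/3$, then the ancestor of $t$ in $\Lambda_{k+1}$ lies within $\ell_Q/3+\ell_Q/7<\ell_Q/2$ of $c_Q$, so its parent is $c_Q$. Put
\[
 B_Q:=B(c_Q,\ell_Q/6),\qquad B_Q^*:=B(c_Q,4\ell_Q).
\]
By the first inclusion, disjoint cubes have disjoint discs $B_Q$.

\smallskip\noindent
\textbf{Step 5: stopping projections.}
For $S\subset\sigma(A)$, let $\mu(S):=\sum_{t\in S}G\Pi_tG$. For the single cube $Q$ of generation $k_0$, put $R_Q:=1$. For every later cube, let $P_Q$ be the spectral projection of $R_{\hat Q}\mu(Q)R_{\hat Q}$ for $(s\ell_Q,\infty)$, and put
\[
 R_Q:=R_{\hat Q}-P_Q,\qquad n_Q:=\rank P_Q .
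\]
All sums over $Q$ below run over these later cubes. By construction, $R_Q$ is a projection and $R_Q\mu(Q)R_Q\leq s\ell_Q$ for every cube. Since $\mu(Q)\leq\mu(\hat Q)$, we also have
\begin{equation}\label{eq:stop}
 R_{\hat Q}\mu(Q)R_{\hat Q}\leq8s\ell_Q,\qquad P_Q\mu(Q)R_Q=0 .
\end{equation}
The projections $P_Q$ of the cubes containing a given point are mutually orthogonal. In particular, only finitely many $P_Q$ are non-zero, and
\begin{equation}\label{eq:pack}
 s\sum_Qn_Q\ell_Q\leq\sum_Q\tr\big(P_Q\mu(Q)\big)=\sum_{t\in\sigma(A)}\sum_{Q\ni t}\tr\big(P_Q\mu(\{t\})\big)\leq\tr G^2 .
\end{equation}

For a matrix $T$, define
\[
 \mathcal E_Q(T):=R_{\hat Q}TR_{\hat Q}-R_QTR_Q=P_QTR_{\hat Q}+R_QTP_Q .
\]
This matrix has rank at most $2n_Q$ and norm at most $2\|R_{\hat Q}TR_{\hat Q}\|$. Along the cubes containing $t$, the projections $R_Q$ are eventually constant, while $\ell_Q\to0$. Hence $R_Q\mu(\{t\})R_Q=0$ for small cubes, and telescoping gives
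\begin{equation}\label{eq:tele}
 \mu(\{t\})=\sum_{Q\ni t}\mathcal E_Q(\mu(\{t\})).
\end{equation}
By~\eqref{eq:stop}, the matrix $a_Q:=\mathcal E_Q(\mu(Q))$ equals $P_Q\mu(Q)P_Q$ and has norm at most $8s\ell_Q$.

\smallskip\noindent
\textbf{Step 6: decomposition of $K(z)$.}
Fix $\eps>0$ smaller than $\ell_Q$ for all cubes with $n_Q\neq0$. Define
\begin{gather*}
 g:=\sum_Q\frac{\one_{B_Q}}{\nu(B_Q)}\,a_Q,\qquad h_Q:=\frac{\mathcal C^\nu_\eps\one_{B_Q}}{\nu(B_Q)},\\
 Y_Q(z):=\mathcal E_Q\bigg(\sum_{t\in Q}\Big(\frac1{t-z}-h_Q(z)\Big)\mu(\{t\})\bigg).
\end{gather*}
By~\eqref{eq:tele}, $K=\mathcal C^\nu_\eps g+\sum_QY_Q$. We estimate $Y_Q(z)$ by its rank if $z\in B_Q^*$, and by its trace norm otherwise. This gives
\begin{equation}\label{eq:three}
 n(2s,K(z))\leq\frac{\|\mathcal C^\nu_\eps g(z)\|_2^2}{s^2}+\frac1s\sum_{Q:\,z\notin B_Q^*}\|Y_Q(z)\|_1+\sum_{Q:\,z\in B_Q^*}2n_Q .
\end{equation}
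We show that the $\nu$-integral of each of the three terms is $\lesssim\sum_Qn_Q\ell_Q$. For the last one, this follows from~\eqref{eq:reg}.

Consider the first term. If $Q\neq Q'$ and $B_Q$ meets $B_{Q'}$, then the two cubes have a common point, and so $a_Qa_{Q'}=0$. The centres of the cubes lie in $\partial E$. By \eqref{eq:L2} and \eqref{eq:reg},
\[
 \int\|\mathcal C^\nu_\eps g\|_2^2\dd\nu\lesssim\sum_Q\frac{\|a_Q\|_2^2}{\nu(B_Q)}\lesssim s^2\sum_Qn_Q\ell_Q .
\]

For the second term, let $n_Q\neq0$ and $z\notin B_Q^*$. Then $h_Q(z)$ is the $\nu$-mean of $(\tau-z)^{-1}$ over $\tau\in B_Q$. Hence
\[
 \Big|\frac1{t-z}-h_Q(z)\Big|\lesssim\frac{\ell_Q}{|z-c_Q|^2},\qquad\forall t\in Q .
\]
For any numbers $\varphi_t$, the Cauchy--Schwarz inequality and~\eqref{eq:stop} give
\[
 \Big\|\sum_{t\in Q}\varphi_tR_{\hat Q}\mu(\{t\})R_{\hat Q}\Big\|\leq8s\ell_Q\max_{t\in Q}|\varphi_t| .
\]
Consequently, $\|Y_Q(z)\|_1\lesssim sn_Q\ell_Q^2|z-c_Q|^{-2}$. By~\eqref{eq:reg}, the $\nu$-integral of this bound over $\CC\setminus B_Q^*$ is $\lesssim sn_Q\ell_Q$.

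Now \eqref{eq:three} and \eqref{eq:pack} show that \eqref{eq:weak} holds with $p=1$ and $\gamma\lesssim\|V\|_1$. Lemmas~\ref{lem:BS} and~\ref{lem:red} complete the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:john}}
The John condition is necessary by Lemma~\ref{lem:john}. Conversely, suppose that it holds, and choose $p\geq1$ with $(1+\frac1{24\kappa})^p\geq12$. Fix $z_0\notin E$, put $\delta_0:=\delta(z_0)$, and let $\Gamma$ be a curve from $z_0$ satisfying~\eqref{eq:john}. Then
\[
 \delta(\Gamma(l))\geq\max\{l/\kappa,\ \delta_0-l\}\geq\frac{\delta_0+l}{3\kappa}.
\]
Starting from $l_0:=0$, define $z_k:=\Gamma(l_k)$, $\delta_k:=\delta(z_k)$, and $l_{k+1}:=l_k+\delta_k/8$. At each step, $\delta_0+l_k$ grows at least by the factor $1+\frac1{24\kappa}$. Hence
\begin{equation}\label{eq:growth}
 \delta_k^p\geq12^k\Big(\frac{\delta_0}{3\kappa}\Big)^p .
\end{equation}

Let $\alpha_k$ and $\beta_k$ be the normalized area measures of $B(z_k,\delta_k/4)$ and $B(z_k,\delta_k/2)$, respectively. We have $|z_{k+1}-z_k|\leq\delta_k/8$ and $\frac78\delta_k\leq\delta_{k+1}\leq\frac98\delta_k$. Thus $B(z_k,\delta_k/4)\subset B(z_{k+1},\delta_{k+1}/2)$, and $\alpha_k\leq6\beta_{k+1}$. The radial function
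\[
 u_k(w):=\int\log|w-\zeta|\dd(\beta_k-\alpha_k)(\zeta)
\]
vanishes outside $B(z_k,\delta_k/2)$ and satisfies $0\leq u_k\leq u_k(z_k)=\log2$. On that disc $\delta\geq\delta_k/2$, so the sum $u:=\sum_{k\geq0}6^ku_k$ is locally finite. It is subharmonic, because
\[
 \frac1{2\pi}\Delta u=\beta_0+\sum_{k\geq0}6^k(6\beta_{k+1}-\alpha_k)\geq0 .
\]

By~\eqref{eq:growth}, $6^k\leq2^{-k}(6\kappa\delta/\delta_0)^p$ wherever $u_k\neq0$. Therefore $u\leq2\log2\cdot(6\kappa\delta/\delta_0)^p$, while $u(z_0)\geq\log2$. It follows that the largest subharmonic minorant of $\delta^p$ is at least $\frac12(6\kappa)^{-p}\delta_0^p$ at $z_0$. As $z_0$ was arbitrary, \eqref{eq:comp} holds with $M=2(6\kappa)^p$.
\qed

%=============================================================%
\section{Optimality of the bound for self-adjoint operators}\label{sec:opt}
%=============================================================%

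Three finite-dimensional examples show the limits of Theorem~\ref{thm:sa}.

First, the constant $1$ of Kato's theorem is lost for non-self-adjoint perturbations. For the familiar pair
\[
 H_0=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad H_V=\begin{pmatrix}0&1\\0&0\end{pmatrix},
\]
the sum of the distances is $2$, whereas $\|V\|_1=1$. The best constant in~\eqref{eq:main} thus lies between $2$ and $128$.

Second, there is no uniform constant in~\eqref{eq:kato} for $0<p<1$, even for a delta potential. Let $H_0$ be the restriction of~\eqref{eq:model}, with $w=0$, to the sites $1,\dots,n$. Its eigenvalues are simple. Its normalized eigenvectors $\psi_k$ satisfy $|\psi_k(1)|^2\leq2/(n+1)$ and $\sum_k|\psi_k(1)|^2=1$. For the potential equal to $\eps$ at the first site and to zero elsewhere, first order perturbation theory gives
\[
 \lim_{\eps\to0}|\eps|^{-p}\sum_{\la\in\sigma_{\rm p}(H_V)}\dist(\la,\sigma(H_0))^p=\sum_{k=1}^n|\psi_k(1)|^{2p}\geq\Big(\frac{n+1}2\Big)^{1-p}.
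\]

Third, for Hermitian matrices $H_0$ and $V$, the eigenvalues of $H_0$ and $H_V$ can be paired so that the total displacement is at most $\|V\|_1$. This stronger statement fails for general $V$, whatever constant is allowed; compare~\cite{Kah}. Let $S$ be the $n\times n$ matrix with ones above the diagonal and zeros elsewhere, and put
\[
 H_0:=\frac\ii n(S-S^*),\qquad V:=\frac\ii n(1+S+S^*).
\]
Then $V$ is $\ii$ times a projection of rank one, and $H_V=\frac\ii n(1+2S)$ has the single eigenvalue $\ii/n$. The eigenvectors of $H_0$ are $(\zeta^j)_{j=1}^n$ with $\zeta^n=-1$, and its eigenvalues are $\frac1n\cot\frac{(2k-1)\pi}{2n}$, $k=1,\dots,n$. Every pairing therefore costs at least $(\frac2\pi+o(1))\log n$. So no argument that pairs the eigenvalues can prove Theorem~\ref{thm:sa}.

%=============================================================%
\section{Examples for Theorems~\ref{thm:normal} and~\ref{thm:john}}\label{sec:ex}
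%=============================================================%

If $E$ is convex, then $\delta$ is convex, hence subharmonic, and all $p\geq1$ are admissible, in agreement with~\cite{Ha11}. At the other extreme, Theorem~\ref{thm:john} shows that no exponent is admissible if $\CC\setminus E$ has a bounded component. This happens for the discrete Laplacian with unequal positive hopping rates, whose spectrum is an ellipse. A connected complement is not sufficient: the union of two externally tangent closed discs violates~\eqref{eq:john} near the point of tangency.

\smallskip\noindent
\textbf{Unitary operators and analytic arcs.}
Suppose that $\CC\setminus E$ is connected, and that on some neighbourhood of $E$ there is a subharmonic function $F_0$ comparable to $\delta$. Then $p=1$ is admissible.

To see this, choose $\eta>0$ such that $F_0$ is defined on $\{\delta<2\eta\}$. By Runge's theorem, for each $z\notin E$ there is a polynomial $P$ with $|P|\leq1$ on $E$ and $|P(z)|>1$. The function $\log^+|P|$ is subharmonic and Lipschitz, and it vanishes on $E$. Add finitely many such functions to the distance from the convex hull of $E$. This yields a subharmonic function $u\geq0$ which is at most a multiple of $\delta$ everywhere and comparable to $\delta$ on $\{\delta\geq\eta\}$. For large $c$, the function equal to $\max\{F_0,cu\}$ on $\{\delta<2\eta\}$ and to $cu$ on $\{\delta>\eta\}$ is subharmonic and comparable to $\delta$.

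The local hypothesis is invariant under conformal maps of a neighbourhood of $E$. By Theorems~\ref{thm:sa} and~\ref{thm:normal}, it holds for every compact subset of $\RR$. Hence $p=1$ is admissible for every compact subset of a regular real-analytic Jordan arc. In particular, \eqref{eq:kato} holds with $p=1$, and a constant depending on $\sigma(H_0)$, for every unitary $H_0$ whose spectrum is not the whole circle.

\smallskip\noindent
\textbf{Corners.}
Let $E$ be the union of the segments $[0,1]$ and $[0,e^{\ii\theta}]$, where $0<\theta<\pi$. Then $p$ is admissible if $p>\pi/\theta$, and it is not admissible if $p<\pi/\theta$.

Indeed, a subharmonic minorant of $\delta^p$ is non-positive on both segments. By the maximum principle, it is at most a multiple of $|z|^{\pi/\theta}$ in the sector between them, near the origin. On the bisector, $\delta(z)$ is comparable to $|z|$. So \eqref{eq:comp} forces $p\geq\pi/\theta$.

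Conversely, let $p>\pi/\theta$, and put $\eta:=\frac13\sin\frac{\theta-\pi/p}2$. Each $z\notin E$ is the vertex of an open sector of opening $\theta$ disjoint from $E$. After a rotation, its axis points in the positive real direction. For $r\geq0$ and $|\phi|\leq\pi/(2p)$, we have
\[
 \delta(z+re^{\ii\phi})\geq\max\{3\eta r,\ \delta(z)-r\}\geq\eta(\delta(z)+r).
\]
Hence $\delta(z'+re^{\ii\phi})\geq\eta r$, where $z':=z-\eta\delta(z)$. The function equal to $(\eta r)^p\cos p\phi$ at these points $z'+re^{\ii\phi}$, and to zero elsewhere, is a subharmonic minorant of $\delta^p$. Its value at $z$ is $\eta^{2p}\delta(z)^p$, so \eqref{eq:comp} holds with $M=\eta^{-2p}$.

Thus bending a segment through any angle, however small, destroys Kato's inequality in the trace class, whereas removing from it any open set does not.

%=============================================================%
\end{document}
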